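\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\CP}{\mathcal{C}}
\newcommand{\GE}{\mathfrak{g}}
\DeclareMathOperator{\ASC}{\mathsf{asc}}
\DeclareMathOperator{\LAB}{\mathsf{lab}}
\DeclareMathOperator{\WT}{\mathsf{wt}}

\title[Rogers-Ramanujan multipartition identities]{$A_{r-1}$ Rogers-Ramanujan multipartition identities of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{integer partitions, Rogers-Ramanujan identities, vertex operators, cylindric partitions, Cohen-Macaulay modules}
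\subjclass[2020]{Primary~11P84, Secondary~17B69, 05E40}

\begin{document}

\begin{abstract}
For every standard module of the affine Lie algebra of type $A^{(1)}_{r-1}$, we give an explicit set of $(r-1)$-tuples of partitions counted by the principal character, and a vertex operator basis indexed by this set. For $r=3$, these are bipartition identities of all levels; Tsuchioka obtained such identities for two modules of level 3. We also prove the positivity conjecture of Corteel-Dousse-Uncu and Warnaar on cylindric partitions, for all ranks, levels and profiles. The proofs use $P$-partitions, the Cauchy determinant and a Koszul complex of Cohen-Macaulay modules.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The successive rank identities}
Let $\lambda$ be a partition with conjugate $\lambda'$. Its successive ranks are the numbers $\lambda_a-\lambda'_a$ for those $a$ with $\lambda_a\geq a$. We write $(a;q)_n=\prod_{0\leq j<n}(1-aq^j)$ and $(a_1,\dots,a_s;q)_n=\prod_i(a_i;q)_n$. Andrews~\cite{An} and Bressoud~\cite{Br} extended the Rogers-Ramanujan identities as follows.
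\begin{quotation}
Let $c_0,c_1\geq0$ and $k=c_0+c_1\geq1$. The partitions whose successive ranks lie in $[1-c_0,c_1-1]$ have the generating function
$(q^{c_0+1},q^{c_1+1},q^{k+2};q^{k+2})_\infty/(q;q)_\infty$.
\end{quotation}
For $k=3$, passing to the diagonal hook lengths gives the two Rogers-Ramanujan identities. In general, the product is the principal character of the standard module $V(c_0\Lambda_0+c_1\Lambda_1)$ of type $A^{(1)}_1$.

In~\cite{Ts}, Tsuchioka proved bipartition identities for the modules $V(\Lambda_0+\Lambda_1+\Lambda_2)$ and $V(3\Lambda_0)$ of type $A^{(1)}_2$, together with vertex operator bases and positive series. He asked for a generalization to higher levels, and he suggested that the sum side in type $A^{(1)}_{r-1}$ should involve $(r-1)$-colored partitions. In this paper we obtain identities, bases and positive series for all standard modules of type $A^{(1)}_{r-1}$.

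\subsection{The main result}\label{mainse}
Throughout, we fix $r\geq2$, $k\geq1$ and a profile $\bc=(c_i)_{i\in\Z/r\Z}$ of level $k$, i.e., a family of nonnegative integers with sum $k$. A multipartition is an $(r-1)$-tuple $\bl=(\lambda^{(1)},\dots,\lambda^{(r-1)})$ of partitions, and $|\bl|=\sum_j|\lambda^{(j)}|$. We define its successive ranks by encoding it as a word.

A word is an infinite sequence $w=w_1w_2\cdots$ in the letters $0,\dots,r-1$ in which all but finitely many letters are $r-1$. For $m\geq0$, the gap $m$ is the place after the first $m$ letters. It is an ascent if $m\geq1$ and $w_m<w_{m+1}$.

\begin{Def}\label{insdef}
Let $u$ be a word with $d$ ascents whose letters all exceed $i$. Let $\lambda$ be a partition and $e=\#\{a\mid\lambda_a\geq d+a\}$. We insert $i$ into $u$ along $\lambda$ in two steps.
\begin{enumerate}
\item Simultaneously for $1\leq a\leq e$, put a letter $i$ into the $(\lambda_a-d-a+1)$-th non-ascent gap of $u$ from the left.
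\item Successively for each part $\lambda_a$ with $a>e$, put a letter $i$ into the $\lambda_a$-th ascent from the right.
\end{enumerate}
The word $w(\bl)$ is obtained from $(r-1)(r-1)\cdots$ by inserting $r-1-j$ along $\lambda^{(j)}$ for $j=1,\dots,r-1$ in this order.
\end{Def}

Let $\ASC(\bl)$ be the number of ascents of $w=w(\bl)$. For an ascent $m$, let $n_i(m)$ be the number of letters $i$ in $w_1\cdots w_m$. The successive ranks of $\bl$ are the vectors
\[
\boldsymbol{\rho}(m)=(\rho_i(m))_{i\in\Z/r\Z},\qquad \rho_i(m)=n_i(m)-n_{i-1}(m).
\]
We consider the following conditions on an ascent $m$.
\begin{enumerate}
\item[(D1)] $\rho_i(m)\leq c_i$ for all $i\in\Z/r\Z$.
\item[(D2)] $\sum_{w_m<i\leq w_{m+1}}(c_i-\rho_i(m))\geq2$.
\end{enumerate}

\begin{Thm}\label{main}
Let $\RR_{\bc}$ be the set of multipartitions $\bl$ such that every ascent of $w(\bl)$ satisfies (D1) and (D2). Put $c_{ij}=j-i+c_i+\dots+c_{j-1}$. Then
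\begin{equation}\label{prod}
\sum_{\bl\in\RR_{\bc}}q^{|\bl|}
=\frac{(q^{k+r};q^{k+r})_\infty^{r-1}}{(q;q)_\infty^{r-1}}
\prod_{1\leq i<j\leq r}(q^{c_{ij}},q^{k+r-c_{ij}};q^{k+r})_\infty .
\end{equation}
\end{Thm}

For $r=2$, the $a$-th ascent from the right has $n_1=\lambda_a-a$ and $n_0=\lambda'_a-a+1$. Thus the ascents are the diagonal hook lengths, and Theorem~\ref{main} is the theorem of Andrews and Bressoud. For $r=3$, it gives a bipartition identity for every dominant integral weight of positive level.

\begin{Ex}
Let $\bc=(c_0,c_1,c_2)=(2,1,0)$, the level 3 case left aside in~\cite{Ts}. Omitting the tails $222\cdots$, the words of the elements of $\RR_{\bc}$ of sizes $1$ to $4$ are
\[
0;\qquad 00,\ 10;\qquad 100,\ 110;\qquad 1100,\ 2100,\ 010,\ 011.
\]
The corresponding bipartitions are
\[
(\emptyset,1);\quad(\emptyset,11),(1,1);\quad(1,11),(11,1);\quad(11,11),(2,11),(1,21),(11,2),
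\]
in agreement with $1/(q,q^2;q^3)_\infty=1+q+2q^2+2q^3+4q^4+\cdots$.
\end{Ex}

\subsection{Lie theoretic interpretations}\label{liese}
Lepowsky-Wilson~\cite{LW} and Meurman-Primc~\cite{MP} explained identities of Rogers-Ramanujan type by vertex operator bases of the standard modules of type $A^{(1)}_1$. Tsuchioka's bases are of the same kind. We attach a basis to Theorem~\ref{main}, with one vertex operator for each ascent.

Let $\GE$ be the affine Lie algebra of type $A^{(1)}_{r-1}$ in the principal realization, with central element $\kappa$. With matrix units indexed by $\Z/r\Z$, its Chevalley generators are $E_{i,i+1}\otimes t$, $E_{i+1,i}\otimes t^{-1}$ and $h_i=E_{ii}-E_{i+1,i+1}+\kappa/r$. The elements $B(n)=\sum_iE_{i,i+n}\otimes t^n$ for $n\notin r\Z$, together with $\kappa$, span the principal Heisenberg subalgebra. Put
\[
h_i(\zeta)=\frac{\kappa}{r}+\sum_{n\in\Z}\bigl((E_{i,i-n}-E_{i+1,i+1-n})\otimes t^{-n}\bigr)\zeta^n .
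\]
Write $\Lambda=\sum_ic_i\Lambda_i=\Lambda_{s_1}+\dots+\Lambda_{s_k}$. We regard $V(\Lambda)$ as the submodule of $W=V(\Lambda_{s_1})\otimes\dots\otimes V(\Lambda_{s_k})$ generated by the tensor product $v$ of the highest weight vectors. For a profile $\bd$ of level $k$, define operators on $W$ by
\[
X_{\bd}(\zeta)=\sum_{n\in\Z}X_{\bd}(-n)\zeta^n=\sum h_{i_1}(\zeta)\otimes\dots\otimes h_{i_k}(\zeta),
\]
where $(i_1,\dots,i_k)$ runs over the sequences that contain each $i$ exactly $d_i$ times. They are regularized polynomials in the principal vertex operators of $\GE$, and they preserve $V(\Lambda)$ (see Lemma~\ref{preserve}).

\begin{Thm}\label{basis}
The vectors
\[
B(-\mu_1)\cdots B(-\mu_\ell)\,X_{\bc-\boldsymbol{\rho}(m_1)}(-m_1)\cdots X_{\bc-\boldsymbol{\rho}(m_N)}(-m_N)\,v
\]
form a basis of $V(\Lambda)$. Here $(\mu_1,\dots,\mu_\ell)$ runs over the partitions with no part divisible by $r$, the multipartition $\bl$ runs over $\RR_{\bc}$, and $m_1>\dots>m_N$ are the ascents of $w(\bl)$.
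\end{Thm}

\subsection{Positive series}\label{posse}
A cylindric partition~\cite{GK} of profile $\bc$ is a family $\pi=(\pi^{(i)})_{i\in\Z/r\Z}$ of partitions with $\pi^{(i)}_j\geq\pi^{(i+1)}_{j+c_{i+1}}$ for all $i,j$. Let $\CP$ be the set of these, let $\max(\pi)$ be the largest entry of $\pi$, and let $|\pi|$ be the sum of its entries. Put $g=\gcd(r,k)$. Following~\cite{Wa}, define $Q_{N,\bc}(q)$ by
\[
G_{\bc}(x,q)=(xq;q)_\infty\sum_{\pi\in\CP}x^{\max(\pi)}q^{|\pi|}
=\sum_{N\geq0}\frac{Q_{N,\bc}(q)}{(q^g;q^g)_N}x^N .
\]

\begin{Thm}\label{pos}
We have $G_{\bc}(x,q)=\sum_{\bl\in\RR_{\bc}}x^{\ASC(\bl)}q^{|\bl|}$. Moreover, every $Q_{N,\bc}(q)$ is a polynomial with nonnegative integer coefficients, and
\[
Q_{N,\bc}(1)=\Bigl(\frac gr\binom{k+r-1}{r-1}-g\Bigr)^N .
\]
\end{Thm}

The search for positive sum sides in type $A^{(1)}_2$ goes back to Andrews-Schilling-Warnaar~\cite{ASW}; see~\cite{CW,CDU,Ts,Wa} for later results. The positivity of $Q_{N,\bc}$ was conjectured by Corteel-Dousse-Uncu~\cite[Conjecture~4.2]{CDU}. Warnaar stated it for $r=3$ and $3\nmid k$ in~\cite[Conjecture~2.7]{Wa}, and for arbitrary rank in~\cite[Conjecture~8.4]{Wa}. He credits the assertions of these conjectures on polynomiality and on $q=1$ to Welsh.

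Recently, Huang-Lau-Ono~\cite{HLO} proved the positivity when $g=1$ and the profile is balanced, i.e., $c_i=\lfloor(i+1)k/r\rfloor-\lfloor ik/r\rfloor$. The formulas of Chern-Nguyen-Tran-Wakhare~\cite{CNTW} give it for certain further profiles with $r=3$, $g=1$ and $c_2=0$. For arbitrary profiles, Kur\c{s}ung\"oz and \"Omr\"uuzun Seyrek~\cite{KS} proved the positivity of $(q^r;q^r)_N\sum_{\max(\pi)\leq N}q^{|\pi|}$. Theorem~\ref{pos} settles the conjecture with no condition on $r$, $k$ or $\bc$.

\begin{Rem}
Two limitations should be noted. First, (D1) and (D2) are rank conditions and $X_{\bd}$ is a composite operator. So at level 3 our sets and bases differ from those of~\cite{Ts}, which use difference conditions and monomials in root vectors. Second, the polynomial $Q_{N,\bc}$ is obtained as a graded dimension, and we do not give a closed multisum for it.
\end{Rem}

\noindent{\bf Organization of the paper.}
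In \S\ref{cyl}, we prove Theorem~\ref{main} and a triangularity lemma. In \S\ref{vert}, we apply the lemma to vertex operators and prove Theorem~\ref{basis}. In \S\ref{strip}, we introduce operators that add and remove strips of cylindric partitions, and we compute their relations. These are used in \S\ref{series} to prove Theorem~\ref{pos}.

\section{The cylindric partitions}\label{cyl}

The principal character $\chi(\Lambda)$ is the principally graded dimension of $V(\Lambda)$ divided by $(q^r;q^r)_\infty/(q;q)_\infty$. We use the following known result.

\begin{Thm}[{\cite[Proposition~5.1]{Bor}, \cite[Theorem~4.17]{Ti}, \cite{FW}}]\label{borodin}
Both $\chi(\Lambda)$ and $G_{\bc}(1,q)$ are equal to the right hand side of \eqref{prod}.
\end{Thm}

\subsection{A poset on the cylinder}
Let $\Gamma=\Z^2/\Z(r,-k)$, $e_2=(0,1)$ and $e_3=(1,0)$; a third direction $e_1$ will appear in \S\ref{strip}. We write $\gamma\leq\gamma'$ if $\gamma'-\gamma\in\Z_{\geq0}e_2+\Z_{\geq0}e_3$. An element of $\Gamma$, called a cell, is uniquely written as $(i,j)$ with $0\leq i<r$. Its row is $i$ and its label is $\LAB(i,j)=rj+i$. The labeling is injective and order preserving.

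Put $o_i=c_{i+1}+\dots+c_{r-1}$ for $0\leq i<r$, and consider the upper set $P=\{(i,j)\mid j>o_i\}$. By setting $\pi(i,o_i+j)=\pi^{(i)}_j$, we identify $\CP$ with the set of finitely supported, order reversing functions $P\to\Z_{\geq0}$.

For a finite set $T\subseteq P$, let $1_T$ be its indicator function, let $n_i(T)$ be the number of its cells in row $i$, and put
\[
\bd(T)=(c_i-n_i(T)+n_{i-1}(T))_{i\in\Z/r\Z}.
\]
A slice is a finite lower set of $P$. A finite union $S$ of initial segments of the rows is a slice if and only if $\bd(S)$ has no negative entry. A slice $S$ is determined by $|S|$ and $\bd(S)$. The slices of $\pi\in\CP$ are the sets $S_b=\{\gamma\mid\pi(\gamma)\geq b\}$ for $b\geq1$, and we put $S_0=P$.

\subsection{Reduced cylindric partitions}
This subsection adapts Stanley's theory of $P$-partitions~\cite{St}, and the triangularity behind the descent bases of Garsia-Stanton~\cite{GS}, to the infinite poset $P$.

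For $\pi\in\CP$, list the cells of $P$ as $\gamma_1,\gamma_2,\dots$ by decreasing value of $\pi$, breaking ties by increasing label. The list is a linear extension of $P$. A finitely supported function $\pi'\colon P\to\Z_{\geq0}$ is a cylindric partition with the same list if and only if, for all $m\geq1$,
\begin{equation}\label{cone}
\pi'(\gamma_m)-\pi'(\gamma_{m+1})\geq
\begin{cases}1&\text{if }\LAB(\gamma_m)>\LAB(\gamma_{m+1}),\\0&\text{otherwise.}\end{cases}
\end{equation}
We call $\pi$ reduced if it satisfies all of \eqref{cone} with equality. With $N=\max(\pi)$, this means that $S_1\supsetneq\dots\supsetneq S_N\supsetneq S_{N+1}=\emptyset$ and
\begin{equation}\label{desc}
\max\LAB(S_b\setminus S_{b+1})>\min\LAB(S_{b-1}\setminus S_b)\qquad(1\leq b\leq N).
\end{equation}
Put $T_m(\pi)=\{\gamma_1,\dots,\gamma_m\}$. For a partition $\nu$ with $\ell(\nu)$ parts, put $\nu*\pi=\pi+\sum_a1_{T_{\nu_a}(\pi)}$. The next lemma follows from \eqref{cone}: the multiplicity of $m$ in $\nu$ is the excess in the $m$-th inequality.

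\begin{Lem}\label{decomp}
Every element of $\CP$ is uniquely of the form $\nu*\pi$, where $\nu$ is a partition and $\pi$ is reduced. We have $|\nu*\pi|=|\nu|+|\pi|$ and $\max(\nu*\pi)=\ell(\nu)+\max(\pi)$.
\end{Lem}

For any finitely supported function $\pi\colon P\to\Z_{\geq0}$, define
\[
\WT(\pi)=\sum_{\gamma,\gamma'\in P}\min(\pi(\gamma),\pi(\gamma')),\qquad
\|\pi\|=\Bigl(\WT(\pi),\ \sum_{\gamma}\pi(\gamma)\LAB(\gamma)\Bigr).
\]
We order these pairs lexicographically. Note that $\WT(1_T)=|T|^2$.

\begin{Lem}\label{tri}
\begin{enumerate}
\item We have $\WT(\sum_a\pi_a)\geq\sum_a\WT(\pi_a)$. Equality holds if and only if there are no $a,a',\gamma,\gamma'$ with $\pi_a(\gamma)>\pi_a(\gamma')$ and $\pi_{a'}(\gamma)<\pi_{a'}(\gamma')$.
\item Let $\pi\in\CP$, let $\nu$ be a partition, and let $T_a\subseteq P$ be sets with $|T_a|=\nu_a$. Then $\|\pi+\sum_a1_{T_a}\|\geq\|\nu*\pi\|$, with equality only if $T_a=T_{\nu_a}(\pi)$ for all $a$.
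\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) holds for the summand of each pair $(\gamma,\gamma')$. It gives
\[
\WT\Bigl(\pi+\sum_a1_{T_a}\Bigr)\geq\WT(\pi)+\sum_a\nu_a^2=\WT(\nu*\pi).
\]
If equality holds, then $\pi(\gamma)\geq\pi(\gamma')$ whenever $\gamma\in T_a$ and $\gamma'\notin T_a$. Among the sets of size $\nu_a$ with this property, $T_{\nu_a}(\pi)$ is the only one with the least sum of labels.
\end{proof}

\subsection{A proof of Theorem~\ref{main}}
The following is a form of the classical insertion proof of MacMahon's formula for the major index. For $r=2$, compare~\cite{Bu}.

\begin{Lem}\label{wordbij}
The map $\bl\mapsto w(\bl)$ is a bijection from multipartitions to words, and $|\bl|$ is the sum of the ascents of $w(\bl)$.
\end{Lem}

\begin{proof}
Fix $u$ and $i$ as in Definition~\ref{insdef}. Step (1) creates $e$ new ascents. Step (2) keeps the number of ascents, and it is well defined because $\lambda_a\leq d+e$ for $a>e$.

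A word obtained from $u$ by adding finitely many letters $i$ is specified by two pieces of data. The first is the set of non-ascent gaps of $u$ that receive a letter, say $e$ of them. This corresponds to a sequence $\lambda_1\geq\dots\geq\lambda_e\geq d+e$. The second is the number of further letters in each of the $d+e$ ascents. This corresponds to a partition with parts at most $d+e$. So each insertion is a bijection.

Consider one letter put into the $t$-th non-ascent gap of $u$, and suppose that $d'$ ascents lie to its left. It creates the ascent $t+d'$ and shifts $d-d'$ ascents by one. The letters of step (1) also shift each other's ascents by $\binom e2$ in total. Hence step (1) increases the sum of the ascents by $\sum_{a\leq e}(\lambda_a-a+1)+\binom e2=\sum_{a\leq e}\lambda_a$. In step (2), the part $\lambda_a$ shifts $\lambda_a$ ascents by one.
\end{proof}

\begin{Prop}\label{redbij}
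There is a bijection $\pi\mapsto\bl$ from the reduced cylindric partitions to $\RR_{\bc}$ with the following property. The ascents of $w(\bl)$ are $m_b=|S_b|$ for $1\leq b\leq\max(\pi)$, and $\bd(S_b)=\bc-\boldsymbol{\rho}(m_b)$.
\end{Prop}

\begin{proof}
Take slices $S_1\supsetneq\dots\supsetneq S_N\supsetneq\emptyset$. Write down the rows of the cells of $S_N$, of $S_{N-1}\setminus S_N$, \dots, and of $S_1\setminus S_2$, each block in weakly decreasing order. Append $(r-1)(r-1)\cdots$ and call the result $w$. Its ascents are among the numbers $|S_b|$.

Let $m=|S_b|$ and $\mu_i=o_i+n_i(S_b)$. Then $\mu_{i-1}-\mu_i$ is the $i$-th entry of $\bd(S_b)$ for $1\leq i<r$, so $\mu_0\geq\dots\geq\mu_{r-1}$. Condition \eqref{desc} for $b$ says that
\[
r\mu_i+i>r(\mu_j+1)+j
\]
for some row $i$ meeting $S_b\setminus S_{b+1}$ and some row $j$ meeting $S_{b-1}\setminus S_b$. Since $\mu$ is weakly decreasing, this inequality is equivalent to $\mu_i-\mu_j\geq2$. The smallest available $i$ is $w_m$ and the largest available $j$ is $w_{m+1}$. So \eqref{desc} for $b$ holds if and only if $m$ is an ascent satisfying (D2).

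Conversely, any word is weakly decreasing between its ascents and equals $r-1$ after the last one. If its ascents satisfy (D1), it therefore arises from a unique chain of slices whose sizes are its ascents. Now apply Lemma~\ref{wordbij}.
\end{proof}

Lemma~\ref{decomp} and Proposition~\ref{redbij} give
\begin{equation}\label{Gred}
G_{\bc}(x,q)=\sum_{\pi\text{ reduced}}x^{\max(\pi)}q^{|\pi|}=\sum_{\bl\in\RR_{\bc}}x^{\ASC(\bl)}q^{|\bl|}.
\end{equation}
This is the first assertion of Theorem~\ref{pos}. Together with Theorem~\ref{borodin}, it proves Theorem~\ref{main}.

\section{The vertex operators}\label{vert}

\subsection{The tensor product of level 1 modules}
Let $\omega=\exp(2\pi\sqrt{-1}/r)$ and $x_j(\zeta)=\sum_i\omega^{ij}h_i(\zeta)$ for $j\in\Z/r\Z$. Then $x_0(\zeta)=\kappa$ and $[B(n),x_j(\zeta)]=(\omega^{jn}-1)\zeta^nx_j(\zeta)$.

By~\cite{KKLW}, the module $V(\Lambda_s)$ is the Fock space $\C[p_n\mid n>0,\ r\nmid n]$, with $B(-n)=p_n$ and $B(n)=n\,\partial/\partial p_n$. On this space,
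\begin{equation}\label{vo}
x_j(\zeta)=\omega^{sj}\exp\Bigl(\sum_{n>0}(\omega^{jn}-1)\frac{p_n\zeta^n}{n}\Bigr)
\exp\Bigl(-\sum_{n>0}(\omega^{-jn}-1)\zeta^{-n}\frac{\partial}{\partial p_n}\Bigr).
\end{equation}
The constant $\omega^{sj}$ is fixed by $\Lambda_s(h_i)=\delta_{is}$. Normal ordering $x_i(\zeta)x_j(\zeta')$ produces the following power series in $y=\zeta'/\zeta$:
\begin{equation}\label{contr}
\frac{(1-y)(1-\omega^{j-i}y)}{(1-\omega^{-i}y)(1-\omega^jy)}.
\end{equation}
A superscript $(a)$ will refer to the $a$-th tensor factor of $W$.

\begin{Lem}\label{preserve}
The operators $X_{\bd}(n)$ preserve $V(\Lambda)$.
\end{Lem}

\begin{proof}
We use regularized products as in~\cite{MP,Ts}. Put $\Delta(y)=(1+y+\dots+y^{r-1})^2/r^2$. For $i,j\neq0$, the product of $\Delta(y)$ and \eqref{contr} is a polynomial that vanishes at $y=1$. Let $j_1,\dots,j_n\neq0$. Applied to a vector of $W$, the series
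\[
\prod_{b<b'}\Delta(\zeta_{b'}/\zeta_b)\cdot x_{j_1}(\zeta_1)\cdots x_{j_n}(\zeta_n)
\]
therefore has exponents bounded below, and we may set every $\zeta_b$ equal to $\zeta$. The result preserves $V(\Lambda)$. It equals the sum of $x^{(a_1)}_{j_1}(\zeta)\cdots x^{(a_n)}_{j_n}(\zeta)$ over all distinct $a_1,\dots,a_n$. Since $h_i(\zeta)=\frac1r\sum_j\omega^{-ij}x_j(\zeta)$ and $x_0^{(a)}(\zeta)=1$, each $X_{\bd}(\zeta)$ is a linear combination of such sums with $0\leq n\leq k$.
\end{proof}

We adjoin the variables $p^{(a)}_n$ with $r\mid n$ to $W$ and obtain
\[
\widehat W=\C[p^{(a)}_n\mid n>0,\ 1\leq a\leq k].
\]
From now on in this section, $p_n=\sum_ap_n^{(a)}$. The subspace $\widehat V=\C[p_r,p_{2r},\dots]\otimes V(\Lambda)$ is stable under all $p_n$. By Theorem~\ref{borodin}, its graded dimension is $\sum_{\pi\in\CP}q^{|\pi|}$. Put
\[
H^{(a)}(\zeta)=\exp\Bigl(\sum_{n>0}\frac{p^{(a)}_n\zeta^n}n\Bigr)=\sum_{n\geq0}\eta^{(a)}_n\zeta^n,\qquad
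H(\zeta)=\prod_aH^{(a)}(\zeta)=\sum_{n\geq0}\eta_n\zeta^n .
\]
The $\eta^{(a)}_n$ with $n>0$ freely generate the algebra $\widehat W$.

The poset $P$ is the union of $k$ half lines in the direction $e_3$, which we call columns. Exactly $c_i$ of them begin in row $i$. Number them so that column $a$ begins in row $s_a$. To $\eta^{(a)}_n$ we attach the indicator function of the first $n$ cells of column $a$. Then the monomials in the $\eta^{(a)}_n$ are indexed by the finitely supported functions $\pi\colon P\to\Z_{\geq0}$ that weakly decrease along the columns. We write them as $\eta^\pi$, so that $\eta^\pi\eta^{\pi'}=\eta^{\pi+\pi'}$.

Let $\mathcal T$ be the set of finite unions of initial segments of the columns. Then $H(\zeta)=\sum_{T\in\mathcal T}\eta^{1_T}\zeta^{|T|}$. If $T\in\mathcal T$ has $l_a$ cells in column $a$, then
\begin{equation}\label{residue}
\bd(T)=\bigl(\#\{a\mid s_a+l_a\equiv i\bmod r\}\bigr)_{i\in\Z/r\Z}.
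\end{equation}
Indeed, adding a cell in row $i$ changes one residue from $i$ to $i+1$.

\subsection{A proof of Theorem~\ref{basis}}
Let $\pi$ be reduced, with nonempty slices $S_1,\dots,S_N$. Put $m_b=|S_b|$ and $\bd_b=\bd(S_b)$. Let $u_\pi\in\widehat V$ be the coefficient of $\zeta_1^{m_1}\cdots\zeta_N^{m_N}$ in
\begin{equation}\label{HX}
H(\zeta_1)\cdots H(\zeta_N)X_{\bd_1}(\zeta_1)\cdots X_{\bd_N}(\zeta_N)v .
\end{equation}

By \eqref{vo} and \eqref{contr}, we have in the $a$-th factor
\[
\prod_bH^{(a)}(\zeta_b)\cdot x_{j_1}(\zeta_1)\cdots x_{j_N}(\zeta_N)1
=\varphi\prod_b\omega^{s_aj_b}H^{(a)}(\omega^{j_b}\zeta_b),
\]
where $\varphi\in\C[[\zeta_2/\zeta_1,\dots,\zeta_N/\zeta_{N-1}]]$ depends on $j_1,\dots,j_N$ and has constant term $1$. Moreover,
\[
\frac1r\sum_j\omega^{(s_a-i)j}H^{(a)}(\omega^j\zeta)=\sum_{s_a+l\equiv i}\eta^{(a)}_l\zeta^l.
\]
By \eqref{residue}, the series \eqref{HX} therefore has the form
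\[
\sum_{S'_1,\dots,S'_N\in\mathcal T}\varphi_{S'_1,\dots,S'_N}\prod_b\eta^{1_{S'_b}}\zeta_b^{|S'_b|}.
\]
Here $\varphi_{S'_1,\dots,S'_N}\in\C[[\zeta_2/\zeta_1,\dots,\zeta_N/\zeta_{N-1}]]$ has constant term $1$ if $\bd(S'_b)=\bd_b$ for all $b$, and constant term $0$ otherwise.

Let $\nu$ be a partition and $\eta_\nu=\prod_a\eta_{\nu_a}$. We claim that $\eta^{\nu*\pi}$ has coefficient $1$ in $\eta_\nu u_\pi$, and that every other $\pi'\in\CP$ for which $\eta^{\pi'}$ occurs satisfies $\|\pi'\|>\|\nu*\pi\|$.

Each term of $\eta_\nu u_\pi$ has $\pi'=\sum_b1_{S'_b}+\sum_a1_{T_a}$, where $|T_a|=\nu_a$ and $|S'_b|=m_b+\epsilon_b$. The partial sums $\epsilon_1+\dots+\epsilon_b$ are nonnegative and the last one is zero. Since $m_1>\dots>m_N$, we get $\sum_bm_b\epsilon_b\geq0$. By Lemma~\ref{tri}~(1),
\[
\WT(\pi')\geq\sum_b(m_b+\epsilon_b)^2+\sum_a\nu_a^2\geq\WT(\nu*\pi)+\sum_b\epsilon_b^2 .
\]
Suppose that $\WT(\pi')=\WT(\nu*\pi)$ and $\pi'\in\CP$. Then all $\epsilon_b$ vanish, so the term comes from a constant term and $\bd(S'_b)=\bd_b$. Also the sets $S'_b$ and $T_a$ form a chain under inclusion, so they are the slices of $\pi'$. A slice is determined by its size and by $\bd$, hence $S'_b=S_b$. The claim now follows from Lemma~\ref{tri}~(2).

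By the claim and Lemma~\ref{decomp}, the vectors $\eta_\nu u_\pi$ are linearly independent. Comparing graded dimensions, we see that they form a basis of $\widehat V$. Thus the $u_\pi$ span
\[
\widehat V\Big/\sum_{n>0}p_n\widehat V=V(\Lambda)\Big/\sum_{n>0,\ r\nmid n}B(-n)V(\Lambda).
\]
In this quotient, $u_\pi$ equals $X_{\bd_1}(-m_1)\cdots X_{\bd_N}(-m_N)v$. By Proposition~\ref{redbij} and induction on the degree, the vectors in Theorem~\ref{basis} span $V(\Lambda)$. By Theorems~\ref{main} and~\ref{borodin}, their number in each degree equals the dimension. This proves Theorem~\ref{basis}.

\section{Strip operator calculations}\label{strip}

The operators in this section are modeled on the quantum toroidal algebra of $\mathfrak{gl}_1$. Its modules with bases labeled by cylindric partitions were found in~\cite{FFJMM}, and Pieri operators were obtained from shuffle elements in~\cite{FT}. Lemma~\ref{source} is essentially the source identity of~\cite{KN}. Corollary~\ref{shuffle} is a form of the commutativity and Wronski relations of~\cite{FHHSY}. Since our parameters are resonant, we prove everything directly.

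\subsection{Rational identities}
Put $f_t(x,y)=(1-ty/x)/(1-y/x)$. For finite sets $A,B$ of variables, put $f_t(A,B)=\prod_{x\in A,y\in B}f_t(x,y)$. Define
\begin{align*}
\Sigma(X,Y;u)&=\sum_{C\subseteq X}(-u)^{|C|}t^{\binom{|C|}2}\frac{f_t(C,X\setminus C)}{f_t(C,Y)},\\
\Sigma'(X,Y;u)&=\sum_{C\subseteq Y}(-u)^{|C|}t^{\binom{|C|}2}\frac{f_t(Y\setminus C,C)}{f_t(X,C)}.
\end{align*}

\begin{Lem}\label{source}
If $|X|-|Y|=n\geq0$, then $\Sigma(X,Y;u)=(u;t)_n\,\Sigma'(X,Y;t^nu)$. If $n=0$, then also $\Sigma(X,Y;1)\prod_{x\in X}x=\Sigma(X,Y;t)\prod_{y\in Y}y$.
\end{Lem}

\begin{proof}
Let $n=0$ and consider
\[
\det\Bigl(\frac1{1-y/x}-\frac u{1-ty/x}\Bigr)_{x\in X,y\in Y}\Big/\det\Bigl(\frac1{1-y/x}\Bigr)_{x\in X,y\in Y}.
\]
Expanding by linearity in the rows and evaluating the Cauchy determinants gives $\Sigma(X,Y;u)$. Doing the same with the columns gives $\Sigma'(X,Y;u)$. The $(x,y)$ entry at $u=1$ is $y/x$ times the entry at $u=t$, which gives the second assertion.

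As an extra variable $y_0$ tends to $0$, the sum $\Sigma(X,Y\cup\{y_0\};u)$ tends to $\Sigma(X,Y;u)$, and $\Sigma'(X,Y\cup\{y_0\};u)$ tends to $(1-u)\Sigma'(X,Y;tu)$. The case $n>0$ follows by induction.
\end{proof}

Let $q_1,q_2,q_3\in\C\setminus\{0,1\}$ satisfy $q_1q_2q_3=1$, and let $\{i,j,l\}=\{1,2,3\}$. For a set $Z=I\sqcup J$ of $m$ variables, put
\[
\Phi_{ij}(I,J)=f_{q_i}(I,Z)f_{q_j}(Z,J)f_{q_l}(I,J),
\]
where a diagonal factor $f_t(x,x)$ is read as $1-t$.

\begin{Cor}\label{shuffle}
Let $A_a=\sum_{|I|=a}\Phi_{ij}(I,Z\setminus I)$. Then
\[
A_a=\sum_{|I|=a}\Phi_{ji}(Z\setminus I,I),\qquad
\sum_{a=0}^m(q_j^a-q_i^{m-a})\,q_i^{-\binom a2}q_j^{-\binom{m-a}2}A_a=0 .
\]
\end{Cor}

\begin{proof}
Take $t=q_l$. For $x\neq y$ we have $f_{q_i}(x,y)/f_{q_j}(y,x)=q_j^{-1}/f_t(x,q_iy)$. For $x=y$ the same holds with an extra sign. Hence, for $|I|=a$,
\[
\frac{\Phi_{ij}(I,J)}{f_{q_j}(Z,Z)}=(-q_j^{-m})^a\frac{f_t(I,J)}{f_t(I,q_iZ)},\qquad
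\frac{\Phi_{ji}(J,I)}{f_{q_j}(Z,Z)}=(-q_j^{-m})^a\frac{f_t(J,I)}{f_t(Z,q_iI)}.
\]
Apply the two assertions of Lemma~\ref{source} to $(X,Y)=(Z,q_iZ)$. For the second, use
\[
q_j^{ma}q_l^{\binom a2}=q_j^{\binom m2+a}q_i^{-\binom a2}q_j^{-\binom{m-a}2}.\qedhere
\]
\end{proof}

\subsection{Preparations}
Let $\widehat\Gamma=\Z e_1\oplus\Gamma$, ordered by the cone $\sum_{n=1}^3\Z_{\geq0}e_n$. Its elements are called boxes. We identify $\pi\in\CP$ with the finite lower set $\{he_1+\gamma\mid0\leq h<\pi(\gamma)\}$ of $\widehat P=\Z_{\geq0}e_1+P$. Then $\pi^+=\pi\cup(\widehat\Gamma\setminus\widehat P)$ is a lower set of $\widehat\Gamma$. An $n$-strip is a finite set of boxes that contains no pair $b$, $b+e_n$.

Fix a transcendental number $\tau$. Since $\Gamma\cong\Z\times\Z/g\Z$, there is an injective homomorphism $\gamma\mapsto\xi_\gamma$ from $\Gamma$ to $\C^\times$ with $\xi_\gamma^g\in\tau^{\Z}$ for all $\gamma$. Extend it to $\widehat\Gamma$ so that its kernel is $\Z\delta$, where $\delta=e_1+e_2+e_3$. Put $q_n=\xi_{e_n}$. Then $q_1q_2q_3=1$, $q_3^r=q_2^k$, and no $q_n$ is a root of unity.

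\begin{Lem}\label{coinc}
Let $\{i,j,l\}=\{1,2,3\}$. Suppose that $Z\subseteq\widehat\Gamma$ contains no boxes $b,b'$ with $b'\geq b+e_i+e_j$. Then $\xi$ is injective on $Z$. If $b,b'\in Z$ and $\xi_b=q_n\xi_{b'}$, then either $b=b'+e_n$, or $n\neq l$ and $b'=b+\delta-e_n$.
\end{Lem}

\begin{proof}
If $b-b'=d\delta$, the hypothesis forces $d=0$. If $b-b'=e_n+d\delta$, it forces $d\in\{0,-1\}$, and it excludes $d=-1$ for $n=l$.
\end{proof}

We record products by means of the group ring $\Z[\C^\times]$. Let $A\mapsto\bar A$ be its involution induced by inversion. For $A=\sum_\xi A_\xi\cdot\xi$ in this ring, put
\[
[A]=\prod_{\xi\neq1}(1-\xi)^{A_\xi}\in\C^\times,
\]
so that $[A+A']=[A][A']$. A finite set $I$ of boxes stands for the element $\sum_{b\in I}\xi_b$ of the group ring. We also define, in the group ring and not in $\C$,
\[
\beta_n=q_n-1,\qquad\alpha=\beta_1+\beta_2+\beta_3,\qquad
\langle A,B\rangle_n=\beta_nB\bar A-\bar\beta_nA\bar B .
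\]
Thus $[\beta_nJ\bar I]$ is the product $f_{q_n}(I,J)$ evaluated at the numbers $\xi_b$, with all vanishing factors omitted from the numerator and the denominator.

\begin{Lem}\label{flip}
Let $A,B$ be finite sets of boxes. Suppose that no $a\in A$ and $b\in B$ satisfy $a\geq b+e_n$ or $b\geq a+\delta-e_n$. Then $[\langle A,B\rangle_n]=(-1)^{|A\cap B|}q_n^{|A||B|}$.
\end{Lem}

\begin{proof}
For $a\neq b$, the hypothesis gives $y=\xi_b/\xi_a\notin\{1,q_n^{-1}\}$. So the pair contributes $\frac{1-q_ny}{1-y}\cdot\frac{1-1/y}{1-1/(q_ny)}=q_n$. A pair $a=b$ contributes $(1-q_n)/(1-q_n^{-1})=-q_n$.
\end{proof}

\begin{Def}
Let $O=\{(i,o_i+1)\mid0\leq i<r\}\subseteq\widehat P$. On the vector space $\C\CP$ with basis $\{|\pi\rangle\}_{\pi\in\CP}$, define
\begin{align*}
U_n(\zeta)|\pi\rangle&=\sum_I\zeta^{|I|}q_n^{-\binom{|I|}2}\bigl[(\beta_nI-\alpha(\pi+I))\bar I\bigr]\,|\pi\sqcup I\rangle,\\
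D_n(z)|\pi\rangle&=\sum_Jz^{|J|}q_n^{\binom{|J|}2}\bigl[(\bar\beta_nJ+\bar\alpha(\pi-J)+\beta_3O)\bar J\bigr]\,|\pi\setminus J\rangle .
\end{align*}
The first sum runs over the $n$-strips $I$ with $\pi\sqcup I\in\CP$. The second runs over the $n$-strips $J\subseteq\pi$ with $\pi\setminus J\in\CP$.
\end{Def}

Note that every coefficient in these sums is nonzero.

\subsection{Relations among the raising operators and among the lowering operators}

\begin{Prop}\label{same}
All coefficients of $U_2(\zeta)$ and $U_3(\zeta)$ commute with one another, and
\[
U_2(q_3\zeta)U_3(\zeta)=U_2(\zeta)U_3(q_2\zeta).
\]
The coefficients of $D_1(z)$ commute with one another.
\end{Prop}

\begin{proof}
Let $(i,j,l)=(2,3,1)$ or $(1,2,3)$. In both cases $e_l\notin\Z e_i+\Z e_j$, because $r\geq2$. Take $\pi\subseteq\pi'$ in $\CP$ and put $Z=\pi'\setminus\pi$, a convex set of boxes. Call a decomposition $Z=I\sqcup J$ good if $\pi\cup I\in\CP$, $I$ is an $i$-strip and $J$ is a $j$-strip. The coefficient of $|\pi'\rangle$ in $U_j(\zeta')U_i(\zeta)|\pi\rangle$ is
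\begin{equation}\label{two}
[-\alpha\pi'\bar Z]\sum_{(I,J)\text{ good}}\zeta^{|I|}\zeta'^{|J|}q_i^{-\binom{|I|}2}q_j^{-\binom{|J|}2}
\bigl[\beta_iZ\bar I+\beta_jJ\bar Z+\beta_lJ\bar I\bigr].
\end{equation}
A decomposition is good if and only if the following two conditions hold.
\begin{enumerate}
\item[(a)] $b-e_i\notin Z$ for $b\in I$, and $b+e_j\notin Z$ for $b\in J$.
\item[(b)] $b+e_l\notin I$ for $b\in J$.
\end{enumerate}
If $Z$ contains $b$ and $b+e_i+e_j$, then $b+e_i$ violates (a) whether it lies in $I$ or in $J$. In this case \eqref{two} vanishes, and so does its analog with $i$ and $j$ exchanged. We may therefore assume that Lemma~\ref{coinc} applies to $Z$.

In Corollary~\ref{shuffle}, specialize the variable of $b\in Z$ to $\varepsilon_{b}\xi_b$. Here $\varepsilon_{b}$ is an indeterminate attached to the coset of $b$ modulo $\Z e_i+\Z e_j$. Then $\Phi_{ij}(I,J)$ vanishes unless (a) holds.

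Let $\Pi$ be the product of the numerators of $f_{q_i}(b,b+e_j+e_l)$ and of $f_{q_j}(b,b+e_i+e_l)$, taken over all such pairs in $Z$. It is nonzero, because the two boxes of each pair lie in different cosets. Suppose that (a) holds. In a pair of the first kind we have $b+e_j\in Z$, so $b\in I$. In a pair of the second kind we have $b+e_l\in Z$, so $b+e_i+e_l\in J$. Hence all factors of $\Pi$ occur in $\Phi_{ij}(I,J)$. As $\Pi$ is symmetric in $i$ and $j$, they also occur in every surviving $\Phi_{ji}$.

Divide by $\Pi$ and set every $\varepsilon_{b}$ to $1$. By Lemma~\ref{coinc}, the quotient $\Phi_{ij}(I,J)/\Pi$ becomes $0$ if (b) fails, and it becomes the last bracket in \eqref{two} otherwise. Thus Corollary~\ref{shuffle} yields
\[
U_i(\zeta)U_j(\zeta')=U_j(\zeta')U_i(\zeta),\qquad U_i(q_j\zeta)U_j(\zeta)=U_i(\zeta)U_j(q_i\zeta).
\]
Since $q_i$ and $q_j$ are not roots of unity, the second relation shows recursively that the coefficients of $U_i$ and those of $U_j$ generate the same algebra. By the first relation, this algebra is commutative.

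The coefficient of $|\pi\rangle$ in $D_j(\zeta')D_i(\zeta)|\pi'\rangle$ is $[(\bar\alpha\pi+\beta_3O)\bar Z]$ times the sum in \eqref{two}, with every $(e_n,q_n)$ replaced by $(-e_n,q_n^{-1})$. So the same argument applies to the lowering operators.
\end{proof}

\subsection{A Heisenberg relation}

\begin{Prop}\label{heis}
We have $D_1(z)U_2(\zeta)=(z\zeta/q_1;q_3)_r\,U_2(\zeta)D_1(z)$.
\end{Prop}

\begin{proof}
We compare the matrix entries from $|\pi\rangle$ to $|\pi'\rangle$. Put $\sigma=\pi\cap\pi'$, $I=\pi'\setminus\pi$ and $J=\pi\setminus\pi'$. Both entries vanish unless $I$ is a $2$-strip and $J$ is a $1$-strip, so we assume this.

\emph{Step 1: the intermediate states.}
The lower sets $L=\pi^++e_2$ and $L'=\pi'^++e_1$ satisfy
\[
\pi^+\cup\pi'^+\subseteq L\cap L',\qquad L\cup L'\subseteq\sigma^++e_1+e_2 .
\]
Define
\[
X=(L\cap L')\setminus(\pi^+\cup\pi'^+),\quad
Y'=(\sigma^++e_1+e_2)\setminus(L\cup L'),\quad Y=Y'-e_1-e_2 .
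\]
For $b\in Y$, both $b+e_1$ and $b+e_2$ lie in $\widehat P$, and hence so does $b$. Thus $Y=\{b\in\sigma\mid b+e_1\notin\pi,\ b+e_2\notin\pi'\}$.

The intermediate states of $D_1U_2$ are the sets $\pi\cup\pi'\cup C$, where $C\subseteq X$ and no $b\in C$ has $b-e_3\in X\setminus C$. Those of $U_2D_1$ are the sets $\sigma\setminus C$, where $C\subseteq Y$ and no $b\in C$ has $b+e_3\in Y\setminus C$. We call these subsets $C$ allowed.

Use $1_{L\cap L'}+1_{L\cup L'}=1_L+1_{L'}$, and note that $\widehat P$ is the disjoint union of the quadrants $b+\Z_{\geq0}e_1+\Z_{\geq0}e_2$ for $b\in O$. We find that the disjoint sets $X$ and $Y'$ are finite, and that
\[
X-Y'=O-(\sigma+I+J)+q_1(\sigma+I)+q_2(\sigma+J)-q_1q_2\sigma
\]
in the group ring. In particular, $|X|=|Y'|+r$. Multiplying by $\beta_3$, we get
\begin{equation}\label{Omega}
\begin{split}
\Omega&:=\beta_3(X-Y')=\beta_3X+\bar\beta_3Y\\
&\phantom{:}=\beta_3O+(\bar\alpha-\alpha)\sigma+(\bar\beta_2-\beta_1-\beta_3)I+(\bar\beta_1-\beta_2-\beta_3)J .
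\end{split}
\end{equation}

The set $X\sqcup Y'$ lies in $(\sigma^++e_1+e_2)\setminus\sigma^+$, so Lemma~\ref{coinc} applies to it with $l=3$. Also $b'+e_3\notin X$ for $b'\in Y'$, because $X\subseteq L$ and $b'\notin L$. Therefore, for $t=q_3$, all terms of $\Sigma(X,Y';u)$ and $\Sigma'(X,Y';u)$ are finite. The nonzero terms are exactly those indexed by allowed $C\subseteq X$, and by $C'=C+e_1+e_2$ for allowed $C\subseteq Y$.

\emph{Step 2: the coefficients.}
The brackets attached to $C$ in $D_1U_2$ and in $U_2D_1$ are $[\mathcal A_C]$ and $[\mathcal B_C]$, where
\begin{align*}
\mathcal A_C={}&(\beta_2(I+C)-\alpha(\sigma+I+J+C))(\bar I+\bar C)\\
&+(\bar\beta_1(J+C)+\bar\alpha(\sigma+I)+\beta_3O)(\bar J+\bar C),\\
\mathcal B_C={}&(\beta_2(I+C)-\alpha(\sigma+I))(\bar I+\bar C)\\
&+(\bar\beta_1(J+C)+\bar\alpha(\sigma-C)+\beta_3O)(\bar J+\bar C).
\end{align*}
Expanding and using \eqref{Omega}, we obtain
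\begin{align*}
\mathcal A_\emptyset-\mathcal B_\emptyset&=-\langle I,J\rangle_1-\langle I,J\rangle_2-\langle I,J\rangle_3,\\
\mathcal A_C-\mathcal A_\emptyset&=(\Omega-\beta_3C)\bar C-\langle I,C\rangle_1-\langle I,C\rangle_3-\langle C,J\rangle_1-\langle C,C\rangle_1,\\
\mathcal B_C-\mathcal B_\emptyset&=(\Omega-\bar\beta_3C)\bar C+\langle I,C\rangle_2+\langle C,J\rangle_2+\langle C,J\rangle_3+\langle C,C\rangle_2 .
\end{align*}
Lemma~\ref{flip} applies to every pairing here, for the following reasons.
\begin{itemize}
\item The boxes of $I$ are incomparable with those of $J$.
\item A box $c\in X$ is below no box of $I\cup J$. We have $c\not\geq b+e_2$ for $b\in I\cup X$, and $c\not\geq b+e_1$ for $b\in J\cup X$.
\item A box $c\in Y$ is above no box of $I\cup J$. We have $b\not\geq c+e_2$ for $b\in I\cup Y$, and $b\not\geq c+e_1$ for $b\in J\cup Y$.
\end{itemize}
Hence $[\mathcal A_\emptyset]=[\mathcal B_\emptyset]$, so the two terms with $C=\emptyset$ agree. With $n=|C|$, we also get
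\begin{align*}
[\mathcal A_C-\mathcal A_\emptyset]&=(-1)^nq_2^{n|I|}q_1^{-n|J|-n^2}[(\Omega-\beta_3C)\bar C],\\
[\mathcal B_C-\mathcal B_\emptyset]&=(-1)^nq_2^{n|I|+n^2}q_1^{-n|J|}[(\Omega-\bar\beta_3C)\bar C].
\end{align*}
For allowed $C$, Step 1 shows that no factor vanishes in the following products, and therefore
\begin{align*}
[(\Omega-\beta_3C)\bar C]&=\frac{f_{q_3}(C,X\setminus C)}{f_{q_3}(C,Y')},\\
[(\Omega-\bar\beta_3C)\bar C]&=[\beta_3X\bar C]\,[\bar\beta_3(Y-C)\bar C]
=q_3^{n|X|-n(|Y|-n)}\frac{f_{q_3}(Y'\setminus C',C')}{f_{q_3}(X,C')}.
\end{align*}

\emph{Step 3: the sums.}
In both operator products, the monomial in front of the bracket for $C$ is that for $\emptyset$ multiplied by $(z\zeta)^nq_2^{-n|I|-\binom n2}q_1^{n|J|+\binom n2}$. Put $u=z\zeta/q_1$. Divided by the common term with $C=\emptyset$, the terms of $D_1U_2$ and of $U_2D_1$ are thus
\[
(-u)^nq_3^{\binom n2}\frac{f_{q_3}(C,X\setminus C)}{f_{q_3}(C,Y')}
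\quad\text{and}\quad
(-q_3^ru)^nq_3^{\binom n2}\frac{f_{q_3}(Y'\setminus C',C')}{f_{q_3}(X,C')}.
\]
They sum to $\Sigma(X,Y';u)$ and $\Sigma'(X,Y';q_3^ru)$. Lemma~\ref{source} finishes the proof.
\end{proof}

\section{Positivity of the series}\label{series}

We realize $Q_{N,\bc}(q)/(q^g;q^g)_N$ as the Hilbert series of a free module over a polynomial ring with generators of degrees $g,2g,\dots,Ng$. A similar use of the Cohen-Macaulay property, for invariants of torus knots, is due to Etingof-Gorsky-Losev~\cite{EGL}.

We use two standard facts on finitely generated graded modules (see~\cite[Chapters~1 and~2]{BH}). Depth and dimension do not change under restriction along a finite homomorphism of positively graded $\C$-algebras. A Cohen-Macaulay module of dimension $N$ over a positively graded polynomial ring in $N$ variables is free.

\subsection{A system of parameters}
Let $\mathcal R_N$ be the commutative $\C$-algebra generated by the coefficients of
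\[
\phi(\zeta)=1+\sum_{a=1}^{rN}\phi_a\zeta^a,\qquad\psi(\zeta)=1+\sum_{a=1}^{kN}\psi_a\zeta^a,
\]
subject to $\phi(q_3\zeta)\psi(\zeta)=\phi(\zeta)\psi(q_2\zeta)$. It is graded by $\deg\phi_a=\deg\psi_a=a$. Define $\mathsf p_n\in\mathcal R_N$ by $\phi(\zeta)=\exp(-\sum_{n>0}\mathsf p_n\zeta^n/n)$. Let $\mathcal P_N$ be the polynomial ring with generators of degrees $g,2g,\dots,Ng$. We map these generators to $\mathsf p_g,\mathsf p_{2g},\dots,\mathsf p_{Ng}$.

\begin{Prop}\label{hsop}
The homomorphism $\mathcal P_N\to\mathcal R_N$ is finite.
\end{Prop}

\begin{proof}
Take a complex point $(\phi,\psi)$ of $\mathcal R_N$ at which $\mathsf p_g,\dots,\mathsf p_{Ng}$ vanish. It suffices to show that $\phi=\psi=1$. Write $\phi=\prod_{x\in X}(1-x\zeta)$ and $\psi=\prod_{y\in Y}(1-y\zeta)$ with multisets $X,Y$ in $\C^\times$. The defining relation says that $q_3X\sqcup Y=X\sqcup q_2Y$.

Draw an arrow $x\to q_3x$ for each $x\in X$ and an arrow $q_2y\to y$ for each $y\in Y$. Every vertex has as many incoming as outgoing arrows. So the arrows split into closed walks, say $n$ of them. A closed walk with $a$ arrows of the first kind and $b$ of the second has $q_3^a=q_2^b$. As $\xi$ is injective on $\Gamma$, the pair $(a,b)$ is a positive integer multiple of $(r,k)$. Since $|X|\leq rN$, we get $n\leq N$.

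Suppose that $n\geq1$. For the elements $x\in X$ of the $i$-th walk, all $x^g$ lie in one coset $w_i\tau^\Z$, where $w_i\neq0$. Thus
\[
0=\mathsf p_{jg}=\sum_{i=1}^n\theta_i(\tau^j)w_i^j\qquad(1\leq j\leq n),
\]
where each $\theta_i$ is a Laurent polynomial over $\Z$ with $\theta_i(1)>0$. The resultant of these $n$ forms in $w_1,\dots,w_n$ is a Laurent polynomial in $\tau$ over $\Z$. If $\tau$ is replaced by $1$, the forms have no nontrivial common zero, as one sees by collecting equal $w_i$ and using the Vandermonde determinant. So this Laurent polynomial is not zero, and it does not vanish at the transcendental number $\tau$. This contradicts $w_i\neq0$.
\end{proof}

\subsection{Cohen-Macaulay modules}
Let $M_N$ be the quotient of $\C\CP$ by the span of the $|\pi\rangle$ with $\max(\pi)>N$, graded by $|\pi|$. The lowest $N$ layers of $\widehat P$ consist of $rN$ half lines in the direction $e_2$, and also of $kN$ half lines in the direction $e_3$. So on $M_N$ the series $U_2(\zeta)$ and $U_3(\zeta)$ have degrees at most $rN$ and $kN$. By Proposition~\ref{same}, the assignment $\phi\mapsto U_2$, $\psi\mapsto U_3$ makes $M_N$ a graded $\mathcal R_N$-module.

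\begin{Prop}\label{CM}
The module $M_N$ is free of rank $\binom{k+r-1}{r-1}^N$ over the polynomial ring in $\phi_r,\phi_{2r},\dots,\phi_{Nr}$. In particular, it is a finitely generated Cohen-Macaulay $\mathcal R_N$-module of dimension $N$.
\end{Prop}

\begin{proof}
For $1\leq b\leq N$, let $\mathsf s_b\pi$ be obtained from $\pi$ by adding one cell to every row of each of $S_1,\dots,S_b$. A $2$-strip adds at most one cell to each row of each slice. Hence $\phi_{br}|\pi\rangle$ is a nonzero multiple of $|\mathsf s_b\pi\rangle$ plus terms with lexicographically smaller $(|S_1|,\dots,|S_N|)$.

Every $\pi$ with $\max(\pi)\leq N$ is uniquely of the form $\mathsf s_1^{a_1}\cdots\mathsf s_N^{a_N}\pi_0$, where each difference $S_b\setminus S_{b+1}$ $(1\leq b\leq N)$ of slices of $\pi_0$ misses some row (compare~\cite{KS}). By triangularity, these $\pi_0$ form a basis of $M_N$ over the polynomial ring.

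Given $S_{b+1}$, a profile $\bd(S_b)$ of level $k$ determines the row lengths of $S_b$ up to a common shift. Exactly one shift gives $S_b\supseteq S_{b+1}$ with a difference that misses a row. So the $\pi_0$ correspond to the $N$-tuples of profiles of level $k$.
\end{proof}

For $0\leq n\leq N$, let $\mathsf A_n$ be the space of antisymmetric polynomials in $z_1,\dots,z_n$, and put $K^n=M_{N-n}\otimes\mathsf A_n$. We let $\mathcal R_N$ act on $K^n$ by
\begin{equation}\label{act}
\phi(\zeta)\mapsto U_2(\zeta)\prod_{i=1}^n(z_i\zeta/q_1;q_3)_r,\qquad
\psi(\zeta)\mapsto U_3(\zeta)\prod_{i=1}^n(z_i\zeta/q_1;q_2)_k .
\end{equation}
This respects the defining relation, because $q_3^r=q_2^k$ gives
\[
\frac{(q_3u;q_3)_r}{(u;q_3)_r}=\frac{1-q_3^ru}{1-u}=\frac{(q_2u;q_2)_k}{(u;q_2)_k}.
\]

\begin{Cor}\label{free}
Each $K^n$ is a graded free $\mathcal P_N$-module of finite rank.
\end{Cor}

\begin{proof}
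The space $\mathsf A_n$ is free of rank one over the symmetric polynomials. So, by Proposition~\ref{CM}, $K^n$ is a finitely generated Cohen-Macaulay module of dimension $N$ over $\mathcal R'=\mathcal R_{N-n}\otimes\C[z_1,\dots,z_n]^{\mathfrak S_n}$. The action \eqref{act} comes from a homomorphism $\mathcal R_N\to\mathcal R'$. This homomorphism is finite, since a product of complex polynomials with constant term $1$ equals $1$ only if each factor does. Now apply Proposition~\ref{hsop} and the two standard facts.
\end{proof}

\subsection{A proof of Theorem~\ref{pos}}
Write $D_1(z)=\sum_{m\geq0}\mathsf d_mz^m$. Removing a $1$-strip lowers $\max(\pi)$ by at most one, so $\mathsf d_m$ induces maps $M_N\to M_{N-1}$. By Proposition~\ref{same}, their transposes $\mathsf d_m^*$ make the direct sum of graded duals $M^*=\bigoplus_{N\geq0}M_N^*$ a module over the polynomial ring $\C[\mathsf d_0^*,\mathsf d_1^*,\dots]$.

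We claim that this module is free, with a basis formed by the dual vectors $\langle\pi|\in M^*_{\max(\pi)}$ for reduced $\pi$. The operator $\mathsf d_0^*$ is the inclusion $M^*_{N-1}\to M^*_N$. The vector $\mathsf d_m^*\langle\pi|$ is a combination, with nonzero coefficients, of all $\langle\pi+1_T|$ with $T\subseteq P$, $|T|=m$ and $\pi+1_T\in\CP$. By Lemma~\ref{tri}~(2), the vector $\mathsf d^*_{\nu_1}\mathsf d^*_{\nu_2}\cdots\langle\pi|$ is a nonzero multiple of $\langle\nu*\pi|$ plus terms with larger $\|\cdot\|$. The claim follows from Lemma~\ref{decomp}.

Hence the Koszul complex of $M^*$ with respect to $\mathsf d_0^*,\mathsf d_1^*,\dots$ is a resolution of $M^*/\sum_m\mathsf d_m^*M^*$. Take its component ending in $M_N^*$, which is finite dimensional in each degree, and dualize. We obtain an exact sequence of graded spaces
\begin{equation}\label{koszul}
0\to\mathcal I_N\to K^0\xrightarrow{\partial}K^1\xrightarrow{\partial}\cdots\xrightarrow{\partial}K^N\to0,
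\end{equation}
where, for $y\in M_{N-n}$ and $F\in\mathsf A_n$,
\[
\partial(y\otimes F)=\sum_{i=1}^{n+1}(-1)^{i-1}\bigl(D_1(z_i)y\bigr)\,F(z_1,\dots,z_{i-1},z_{i+1},\dots,z_{n+1}).
\]
The Hilbert series of $\mathcal I_N$ counts the reduced $\pi$ with $\max(\pi)=N$. By \eqref{Gred}, it equals $Q_{N,\bc}(q)/(q^g;q^g)_N$.

By Proposition~\ref{heis}, the map $\partial$ commutes with the action \eqref{act} of $\phi(\zeta)$. So \eqref{koszul} is an exact sequence of graded $\mathcal P_N$-modules. By Corollary~\ref{free}, it splits step by step from the right. Thus $\mathcal I_N$ is a finitely generated graded projective $\mathcal P_N$-module, and therefore it is free. Consequently $Q_{N,\bc}(q)$ counts the elements of a finite homogeneous basis of $\mathcal I_N$ by degree. It is a polynomial with nonnegative integer coefficients.

Finally, put $\varrho=\frac1r\binom{k+r-1}{r-1}$. By Proposition~\ref{CM}, the Hilbert series of $K^n$ is a polynomial with value $(r\varrho)^{N-n}$ at $q=1$, divided by $(q^r;q^r)_{N-n}(q;q)_n$. So $K^n$ has rank $g^N\binom Nn\varrho^{N-n}$ over $\mathcal P_N$. By \eqref{koszul},
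\[
Q_{N,\bc}(1)=\sum_{n=0}^N(-1)^ng^N\binom Nn\varrho^{N-n}=(g\varrho-g)^N .
\]
This completes the proof of Theorem~\ref{pos}.

\end{document}
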